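\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Zn}{\mathcal{Z}_n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SpTn}{\Sp_{T(n)}}
\newcommand{\SpKn}{\Sp_{K(n)}}
\newcommand{\LTn}{L_{T(n)}}
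\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\hPic}{\widehat{\mathrm{Pic}}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\SW}{\mathbb{SW}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}

\title{The Telescopic Picard Group Has Infinite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every prime $p$ and every height $n\ge 2$, the group $\Pic(\SpTn)$ contains a subgroup $\Zn\times\prod_{\NN}\Zp$. Here $\Zn$ is the procyclic group constructed by Keidar, and the second factor is $K(n)$-locally trivial. We also show that $\Pic(\SpTn)$ has a non-zero divisible subgroup.

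The new invertible spectra are infinite tensor products of representation spheres, twisted along the cyclotomic tower. The products converge by a circle-equivariant periodicity theorem, and they are detected in topological cyclic homology.
\end{abstract}

\tableofcontents

\section{Introduction}

All categories in this paper are $\infty$-categories.

\subsection{Background and overview}

\subsubsection*{Chromatic homotopy theory}
At a prime $p$, the height $n$ layer of the stable homotopy category comes in two versions, $\SpKn\subseteq\SpTn$. The smaller one is controlled by the Morava stabilizer group, and the larger one records the $v_n$-periodic stable homotopy groups. They agree for $n\le 1$. Burklund, Hahn, Levy and Schlank \cite{BHLS} proved that they differ for all $n\ge2$, and one would like to know how far apart their basic invariants are.

\subsubsection*{The Picard group}
The study of $\Pic(\SpKn)$ began with Hopkins, Mahowald and Sadofsky \cite{HMS}. It is a profinite group. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} confirmed Hopkins' prediction that its $\Zp$-rank is $2$ for $n\ge 2$.

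On the telescopic side, Carmeli, Schlank and Yanovski \cite{CSY} constructed finite subgroups of $\Pic(\SpTn)$ by Kummer theory. Keidar \cite{Keidar} then proved that the suspension of the unit topologically generates a subgroup
\[
\Zn=\lim_k\ZZ/(p^k(2p^n-2))\subseteq \Pic(\SpTn),
\]
which maps injectively to $\Pic(\SpKn)$. This gives rank at least one. The introduction of \cite{BHLS} announces, as joint work with Carmeli and Yanovski, that the kernel of $\Pic(\SpTn)\to\Pic(\SpKn)$ is infinite for $n\ge2$. We have not seen a proof of that statement and do not use it. It allows the kernel to be a torsion group, so it does not bear on the rank.

Like its $K(n)$-local counterpart, $\Pic(\SpTn)$ is a topological group: an object is close to the unit if it becomes trivial modulo a deep finite type $n$ quotient of the sphere (Definition~\ref{def:topology}). Our main result is the following.

\begin{alphThm}[Theorem~\ref{thm:main}]\label{A}
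Let $p$ be any prime and $n\ge2$. There is a continuous homomorphism
\[
\prod_{\NN}\Zp\longrightarrow\Pic(\SpTn)
\]
which is injective, remains injective in the Hausdorff quotient, and has $K(n)$-locally trivial image. Consequently $\Pic(\SpTn)$ has a subgroup isomorphic to $\Zn\times\prod_{\NN}\Zp$.
\end{alphThm}

This is optimal in two respects. The Hausdorff quotient is metrizable, so each of its torsion-free pro-$p$ subgroups is a product of at most countably many copies of $\Zp$. The hypothesis $n\geq 2$ is necessary, since $\Pic(\Sp_{T(1)})=\Pic(\Sp_{K(1)})$ has rank one.

The same construction shows that the telescopic Picard group is not profinite, even as an abstract group.

\begin{alphThm}[Theorem~\ref{thm:divisible}]\label{B}
Let $p$ be any prime and $n\ge2$. The kernel of $\Pic(\SpTn)\to\Pic(\SpKn)$ has a non-zero divisible subgroup, and $\Pic(\SpTn)$ admits a continuous surjection onto $\QQ_p/\Zp$.
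\end{alphThm}

These results settle the rank, but they fall short of computing the group. We do not determine its torsion or its image in $\Pic(\SpKn)$. In particular, we do not know whether the determinant sphere lifts.

\subsection{Methods}

\subsubsection*{Representation spheres}
The cyclotomic extensions of \cite{CSY} give a tower of $\ZZ/p^j$-Galois extensions $R_j$ of the $T(n)$-local sphere. A faithful character $L_j$ of $\ZZ/p^j$ then defines an invertible spectrum
\[
P_j=\Sigma^{-2}(R_j\otimes S^{L_j})^{h\ZZ/p^j},
\]
which is $K(n)$-locally trivial. Twisting a Galois extension by a sphere with group action is a familiar device, used for instance for the determinant sphere \cite{BBGS}, and we claim no novelty for the definition. Our first tool is a relation between consecutive $P_j$. It lifts the congruence $[p](x)\equiv v_nx^{p^n}$ from formal groups to the telescopic category.

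\begin{alphThm}[Theorem~\ref{thm:periodicity}]\label{C}
Let $M$ be an $\EE_1$-ring which is a finite spectrum of type $n$, and let $L$ be the standard character of the circle. For some power $q$ of $p$ there is a circle-equivariant $T(n)$-equivalence of $M$-modules
\[
M\otimes (S^{L})^{\otimes p^nq}\longrightarrow M\otimes (S^{L^p})^{\otimes q}
\]
compatible with the Euler classes.
\end{alphThm}

The proof follows the pattern of Hopkins and Smith's construction of $v_n$-self-maps \cite{HS}, combining a vanishing line with the Leibniz rule. It implies that the objects $U_j=P_j\otimes P_{j+1}^{-p^n}$ satisfy $U_j^{p^r}\to\one$ as $r\to\infty$, \emph{uniformly} in $j$. We may therefore form infinite products of them, as in the $p$-adic interpolation of \cite{HMS}.

\subsubsection*{Counting}
From the work of Hahn--Wilson \cite{HW} and from \cite{BHLS}, we extract a test spectrum on which a fixed power of the Euler class of $L_j$ has image of length $O(j)$. By Theorem~\ref{C}, the nilpotence order of this Euler class grows like $p^{nj}$. If the $P_j$ had bounded order, a fixed power of the Euler class would be a self-map, and the two estimates would contradict each other. It follows that $P_j$ has order at least a constant times $p^{nj}$ modulo a fixed finite complex.

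\subsubsection*{Norms}
The multiplicative norm along $R_j$ transfers this bound to the restriction of $U_j$ to $R_j$, at the cost of a factor $p^j$. Since $n\ge2$, the remaining bound still tends to infinity. A diagonal argument then proves Theorem~\ref{A}.

\subsection{Organization}
Section~\ref{sec:periodicity} proves Theorem~\ref{C}. Section~\ref{sec:limits} defines the topology on the Picard group and the objects $P_j$. Section~\ref{sec:TC} constructs the test spectrum, and only Theorem~\ref{thm:test} is used from it later. Section~\ref{sec:pic} proves Theorems~\ref{A} and~\ref{B}.

\subsection{Conventions}
\begin{enumerate}
\item We fix $p$ and $n\ge2$, and put $d=p^n-1$. Finite spectra are $p$-local.
\item The unit of $\SpTn$ is $\one$. From Section~\ref{sec:limits} on, a tensor product with a $T(n)$-local factor is formed in $\SpTn$. We write $X^m$ for $X^{\otimes m}$ and $DX$ for the dual of $X$.
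\item Group actions are Borel actions, except in the proof of Lemma~\ref{lem:untwisted}. The circle group is $\TT$.
\item We use the K\"unneth isomorphism for $K(n)$ only as a monoidal structure, so $p=2$ needs no separate treatment.
\end{enumerate}

\section{A periodicity theorem for representation spheres}\label{sec:periodicity}

Let $L$ be the standard character of $\TT$ and $L^p$ its $p$-th tensor power. Put $\sigma=S^L$ and $\rho=S^{L^p}$, with Euler classes $a\colon S^0\to\sigma$ and $a_\rho\colon S^0\to\rho$. The map $f\colon\sigma\to\rho$, $z\mapsto z^p$, satisfies $fa=a_\rho$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:periodicity}
Let $M$ be an $\EE_1$-ring which is a finite spectrum of type $n$. There is a power $q$ of $p$ such that, for every positive multiple $m$ of $q$, there is a $\TT$-equivariant map of left $M$-modules
\[
u\colon M\otimes\sigma^{p^nm}\longrightarrow M\otimes\rho^{m}
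\]
which is a $T(n)$-equivalence and satisfies $u\circ a^{p^nm}\simeq a_\rho^m$.
\end{theorem}

We regard $f/a^d$ as a Laurent series in $a$, and show that a large power of it has no pole modulo $M$.

\subsection{Vanishing lines}

Let $\Syn$ be the category of $\FF_p$-synthetic spectra \cite{Pst}, and let $\mathcal A$ be the dual Steenrod algebra. We use the following facts.
\begin{itemize}
\item There is a symmetric monoidal functor $\nu\colon\Sp\to\Syn$. It preserves the cofiber sequences that are short exact on mod $p$ homology.
\item The spheres $S^{t,s}=\Sigma^{-s}\nu S^{t+s}$ are compact, and the symmetry of $S^{0,s}\otimes S^{0,s}$ is the identity.
\item There is a class $\tau\in\pi_{0,-1}S^{0,0}$ with $\tau^{-1}\nu X=X$.
\item Modules over $S^{0,0}/\tau$ form the stable category of $\mathcal A$-comodules. Here $\nu X/\tau$ corresponds to $H_*X$, and a comodule $N$ has $\pi_{t,s}N=\Ext_{\mathcal A}^{s,t+s}(\FF_p,N)$.
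\item If $X$ is finite of positive type, then $\nu X$ is $\tau$-complete \cite[Appendix A]{BHS}.
\end{itemize}

The \emph{weight} of a bidegree $(t,s)$ is $t-2ds$. Thus $\tau$ has weight $2d$, and suspension raises weight by $2d+1$. Write $Z\ge c$ if $\pi_{t,s}Z=0$ in all weights less than $c$. Let $\cY\subseteq\Syn$ be generated under colimits and extensions by the spheres of weight $\ge0$. Then $\cY$ is closed under tensor products and contains all comodules concentrated in non-negative degrees. If $Z\ge c$ and $Y\in\cY$, then $Z\otimes Y\ge c$.

There is a finite spectrum $X$ of type $n$ such that the Adams $E_2$-page of the $\EE_1$-ring
\[
F=DX\otimes X
\]
has a vanishing line of slope $1/2d$; see \cite[\S4]{HS} or \cite[\S6.3]{Rav}. We fix such an $F$. By $\tau$-completeness, $\nu F\ge-c_F$ for some constant $c_F$.

For a quotient Hopf algebra $\Gamma$ of $\mathcal A$, the comodule $\kk_\Gamma=\mathcal A\,\square_\Gamma\,\FF_p$ is a commutative algebra in $\Syn$ and lies in $\cY$. Let $\Gamma_0$ be the exterior quotient on the generator of degree $2p^n-1$. This generator is $\tau_n$ for $p$ odd and $\xi_{n+1}$ for $p=2$. Put
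\[
\kk=\kk_{\Gamma_0},\qquad I=\fib(S^{0,0}\to\kk).
\]
Then $\pi_{*,*}\kk=\FF_p[v_n]$ with $v_n$ in bidegree $(2d,1)$, so $\kk\ge0$. Also $\Sigma I\in\cY$.

\begin{definition}
An object $Z\in\Syn$ is \emph{convergent} if for every $w$ there is an $s$ such that, for all $Y\in\cY$, the map $I^{s}\otimes Z\otimes Y\to Z\otimes Y$ is zero on homotopy groups of weight at most $w$.
\end{definition}

\begin{lemma}\label{lem:closure}
Convergent objects form a thick subcategory that is closed under bigraded shifts and contains all $\kk$-modules. Moreover, $Z$ is convergent if for every $w$ there is a map from $Z$ to a convergent object with fiber $\ge w$.
\end{lemma}

\begin{proof}
Shifts and retracts are clear. For a $\kk$-module $Z$, the map $I\otimes Z\to Z$ is null.

Let $Z'\to Z\to Z''$ be a cofiber sequence with $Z'$ and $Z''$ convergent. Choose $s'$ for $Z'$ and $w$, and then $s''$ for $Z''$ and $w+(2d+1)s'$. Note that $\Sigma^{s'}I^{s'}\otimes Y\in\cY$. So a class of weight $\le w$ in $I^{s'+s''}\otimes Z\otimes Y$ maps to a class in $I^{s'}\otimes Z\otimes Y$ that comes from $I^{s'}\otimes Z'\otimes Y$. It therefore dies in $Z\otimes Y$.

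For the last claim, a map $Z\to Z''$ with fiber $\ge w+1$ is injective on homotopy groups of weight $\le w$ after tensoring with any $Y\in\cY$.
\end{proof}

\begin{proposition}\label{prop:convergent}
The object $\nu F$ is convergent.
\end{proposition}

\begin{proof}
The fiber of $\nu F\to\nu F/\tau^m$ is $\ge 2dm-c_F$, so by Lemma~\ref{lem:closure} it suffices to treat $\nu F/\tau$. Let $\mathcal A(N)$ be the quotient of $\mathcal A$ dual to the usual finite subalgebra of the Steenrod algebra. The comodule $\kk_{\mathcal A(N)}/\FF_p$ is concentrated in degrees $\ge p^N$. Hence the fiber of $\nu F/\tau\to\nu F\otimes\kk_{\mathcal A(N)}$ is $\ge p^N-c_F-2d-1$. It thus suffices to treat $\nu F\otimes \kk_{\mathcal A(N)}$ for each $N\ge n$.

We pass from $\mathcal A(N)$ to $\Gamma_0$ by finitely many quotients $\Gamma\to\Gamma'$. Each has Hopf kernel $\FF_p[y]/y^e$ with $y$ primitive and $e\in\{2,p\}$. For $p$ odd, kill the powers $\xi_1^{p^i}$ in decreasing order of $i$, then those of $\xi_2$, and so on, and finally the $\tau_i$ with $i\ne n$. For $p=2$, treat the $\xi_i$ in the same way, but keep $\xi_{n+1}$ itself. Milnor's formula for the coproduct shows that each element is primitive at the time it is killed.

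Since $\nu F\otimes\kk$ is convergent, it remains to show that $Z=\nu F\otimes\kk_\Gamma$ is convergent whenever $\nu F\otimes\kk_{\Gamma'}$ is. Coinduce the exact sequence given by $d/dy$ on $\FF_p[y]/y^e$. This gives an exact sequence of $\kk_\Gamma$-modules
\[
0\to\kk_\Gamma\to\kk_{\Gamma'}\to\Sigma^{|y|}\kk_{\Gamma'}\to\Sigma^{e|y|}\kk_\Gamma\to0,
\]
where $\Sigma$ shifts the internal degree. It defines a class $b\in\pi_{e|y|-2,2}\kk_\Gamma$ such that $\kk_\Gamma/b$ is an extension of two shifts of $\kk_{\Gamma'}$. So $Z/b^m$ is convergent for all $m$.

The weight of $b$ is $e|y|-(4p^n-2)$. It could vanish only for $e=2$ and $|y|=2p^n-1$, and that generator is never killed. Recall that $Z\ge-c_F$. If the weight of $b$ is positive, the fibers of $Z\to Z/b^m$ have lower bounds tending to infinity. If it is negative, then $b^m=0$ in the ring $\pi_{*,*}Z$ for large $m$, so $Z$ is a retract of $Z/b^m$. In both cases Lemma~\ref{lem:closure} applies.
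\end{proof}

\subsection{Polar parts}

For a finite spectrum $X$ with $\TT$-action, let $X^{(N)}=\map_{\TT}(S((N+1)L)_+,X)$. This is a finite spectrum, and $X^{h\TT}=\lim_NX^{(N)}$. Define
\[
\Lambda(X)=\lim_N\nu X^{(N)},\qquad
\Lambda^\bullet(X)=\lim_N\big(\nu X^{(N)}\otimes\kk^{\otimes(\bullet+1)}\big).
\]
These functors, and the coaugmentation $\Lambda\to\Lambda^\bullet$, are lax symmetric monoidal. We extend them to ind-objects by filtered colimits. The ind-object $\colim_k\sigma^k$ is an idempotent algebra, and we write $\widetilde X=\colim_kX\otimes\sigma^k$. Put
\[
Q(X)=\cofib(\Lambda(X)\to\Lambda(\widetilde X)).
\]
The image in $Q(X)$ of a class in $\Lambda(\widetilde X)$ is its \emph{polar part}.

\begin{lemma}\label{lem:cells}
Let $X$ be a tensor product of integer powers of $\sigma$ and $\rho$, with underlying sphere $S^x$.
\begin{enumerate}
\item $Q(X)$ has an exhaustive increasing filtration with layers $\nu S^{x+2i}$, $i\ge1$.
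\item The cofiber of $\Lambda^\bullet(X)\to\Lambda^\bullet(\widetilde X)$ is $Q(X)\otimes\kk^{\otimes(\bullet+1)}$.
\item Each map $\Lambda^s(X)\to\Lambda^s(\widetilde X)$ is injective on homotopy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
The cofiber sequences $S(L)_+\to S((N+1)L)_+\to\sigma\otimes S(NL)_+$ give cofiber sequences
\[
X^{(N-1)}\to(X\otimes\sigma)^{(N)}\to S^{x+2},
\]
natural in $N$. All terms have even homology, so $\nu$ preserves them. In the limit, $a\colon\Lambda(X)\to\Lambda(X\otimes\sigma)$ has cofiber $\nu S^{x+2}$. Likewise $a\colon \Lambda^s(X)\to\Lambda^s(X\otimes\sigma)$ has cofiber $\nu S^{x+2}\otimes\kk^{\otimes(s+1)}$. Iterating gives (1) and (2).

An even comodule restricts trivially to $\Gamma_0$, so $\pi_{*,*}(\nu (X\otimes\sigma)^{(N)}\otimes\kk)=H_*((X\otimes\sigma)^{(N)})[v_n]$. Hence the generator of $\nu S^{x+2}\otimes\kk$ lifts to $\Lambda^0(X\otimes\sigma)$. This splits the cofiber sequence for every $s$, which gives (3).
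\end{proof}

Put $U=\rho\otimes\sigma^{-p^n}$, so that $f$ is a class in $\pi_0(U\otimes\sigma^d)^{h\TT}$. On mod $p$ Thom classes, $f$ is multiplication by $p=0$. So the class it defines in $\pi_{0,0}\Lambda(U\otimes\sigma^d)$ vanishes modulo $\tau$, and equals $\tau\tilde f$ for some $\tilde f$. Let
\[
z\in\pi_{0,1}\Lambda(\widetilde U)
\]
be the image of $\tilde f$. The polar part of $z^m$ is a class in $\pi_{0,0}Y_m$, where $Y_m=S^{0,-m}\otimes Q(U^m)$. By Lemma~\ref{lem:cells}, $Y_m$ is built from the spheres $S^{2i-2dm,-m}$ with $i\ge1$, and these have weight $2i$. In particular $Y_m\in\cY$ for every $m$.

\begin{lemma}\label{lem:leibniz}
For every $s$ there is a power $q$ of $p$ such that the polar part of $z^q$ lifts to $I^{s+1}\otimes Y_q$.
\end{lemma}

\begin{proof}
Consider the cosimplicial object
\[
\cP^\bullet(X)=\Lambda^\bullet(X)\times_{\Lambda^\bullet(\widetilde X)}\Lambda(\widetilde X).
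\]
It is lax symmetric monoidal in $X$. For $X=U^m$ it is the fiber of $\Lambda(\widetilde X)\to Q(X)\otimes\kk^{\otimes(\bullet+1)}$. The cosimplicial spectra $\cP^\bullet_m=\map(S^{0,m},\cP^\bullet(U^m))$ have associative pairings $\cP_m^\bullet\otimes\cP_{m'}^\bullet\to\cP_{m+m'}^\bullet$. These are homotopy commutative, because the symmetry of a complex representation sphere is equivariantly homotopic to the identity. Their Bousfield--Kan spectral sequences are therefore multiplicative \cite{BK}. The terms in positive cosimplicial degree are killed by $p$, since $\Lambda(\widetilde X)$ is a constant cosimplicial object and $p=0$ in $\kk$.

We have $\kk\otimes Y_1\ge2$, so $z$ lifts to a class $z_0\in\pi_0\cP^0_1$. The difference $\epsilon$ of the two cofaces of $z_0$ comes from the ideal
\[
\fib(\cP^1(X)\to\Lambda(\widetilde X))=\fib(\Lambda^1(X)\to\Lambda^1(\widetilde X)).
\]
Homotopy classes in this ideal are killed by $p$. They map to zero in $\Lambda^1(X)$ by Lemma~\ref{lem:cells}(3), so their products vanish. Thus $p\epsilon=\epsilon^2=0$, and $z_0^p$ is a cocycle.

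If a power $y$ of $z_0^p$ survives to the $r$-th page, then $d_r(y^p)=py^{p-1}d_r(y)=0$. Hence $z_0^q$ lifts to $\Tot_s\cP^\bullet_q$ for some power $q$ of $p$. It follows that the polar part of $z^q$ vanishes in $\Tot_s(Y_q\otimes\kk^{\otimes(\bullet+1)})$. This object is the cofiber of $I^{s+1}\otimes Y_q\to Y_q$ \cite[\S2]{MNN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodicity}]
A map between the $\tau$-inversions of compact objects lifts to $\Syn$ after multiplication by a power of $\tau$. By the thick subcategory theorem, $M$ is therefore a retract of $\tau^{-1}Z$ for some $Z$ in the thick subcategory generated by the bigraded shifts of $\nu F$. The composite $\Sph\to M\to\tau^{-1}Z$ lifts to a class $\eta\in\pi_{*,*}Z$.

By Proposition~\ref{prop:convergent}, $Z$ is convergent. The product of $\eta$ with the polar part of $z^q$ lies in $\pi_{*,*}(Z\otimes Y_q)$, in a bidegree independent of $q$. By Lemma~\ref{lem:leibniz}, it vanishes for a suitable power $q$ of $p$.

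Now invert $\tau$. The object $Q(U^q)$ becomes the colimit of the cofibers of $(U^q)^{h\TT}\to(U^q\otimes\sigma^k)^{h\TT}$. So the image of $f^q$ in the tensor product of $M$ with one of these cofibers vanishes. This means that there are $l\ge0$ and $u\in\pi_0(M\otimes U^q)^{h\TT}$ with
\[
a^lf^q=a^{l+dq}u.
\]
The classes $a$ and $f$ are central, so $a^lf^{qr}=a^{l+dqr}u^r$ for all $r\geq 1$. If $qr\ge l$, we obtain
\[
a_\rho^{qr}=a^{qr}f^{qr}=a^{p^nqr}u^r.
\]
Replace $q$ by $qr$ and $u$ by $u^r$, for a large power $r$ of $p$. Then $a_\rho^m=a^{p^nm}u^{m/q}$ for every multiple $m$ of $q$. The required map is the $M$-linear extension of $u^{m/q}$.

Finally, use the Thom isomorphisms for $K(n)$, whose $p$-series is $v_nx^{p^n}$. In $K(n)_*(M)[[x]]$ our relation reads $v_n^qx^{p^nq}=x^{p^nq}u(x)$. So the underlying class of $u$ has Hurewicz image $v_n^q$. The map is thus a $K(n)$-equivalence of finite spectra, and hence a $T(n)$-equivalence.
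\end{proof}

\section{Invertible spectra and their limits}\label{sec:limits}

In this section we show that infinite products in $\Pic(\SpTn)$ can be formed, and we introduce the objects to be multiplied.

\subsection{The topology on the Picard group}

Let $v\colon J\to\Sph$ be the fiber of the unit of $F$, and let $M_i$ be the cofiber of $v^{\otimes(i+3)}$ for $i\geq 1$. The cofiber of $v$ is a ring. By a theorem of Burklund \cite[Theorem 1.5]{Bur}, the tower $\cdots\to M_2\to M_1$ therefore refines to a tower of $\EE_3$-algebras. Each $M_i$ is finite of type $n$. Write $\varepsilon_i\colon D_i\to\one$ for the dual of the unit of $\LTn M_i$.

\begin{lemma}\label{lem:tower}
\begin{enumerate}
\item For compact $V\in\SpTn$, the tower $V\otimes J^{\otimes i}$ is pro-zero. Hence $X\simeq\lim_iM_i\otimes X$ for all $X\in\SpTn$, and $\colim_iD_i\simeq\one$.
\item The image of $K(n)_*M_{i+1}\to K(n)_*M_i$ is spanned by the unit.
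\item A $K(n)$-equivalence between compact objects of $\SpTn$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $F\otimes v$ is null and $\LTn F$ generates the compact objects, which gives the first claim of (1). The other two can be checked after tensoring with $F$. Part (2) holds because $K(n)_*v=0$. For (3), a compact object is the image of an idempotent on the localization of a finite type $n$ spectrum. If it is $K(n)$-acyclic, the idempotent is nilpotent by the nilpotence theorem \cite{HS}, hence zero.
\end{proof}

\begin{definition}\label{def:topology}
Write $\Pic=\Pic(\SpTn)$. Let $\Pic_i\subseteq\Pic$ be the subgroup of those $P$ for which $M_i\otimes P\simeq M_i$ as $T(n)$-local left $M_i$-modules. We give $\Pic$ the group topology in which the $\Pic_i$ form a basis of neighborhoods of $\one$, and put $\hPic=\lim_i\Pic/\Pic_i$. For a commutative algebra $R$ in $\SpTn$, define $\Pic_i(R)\subseteq\Pic(R)$ in the same way, using $M_i\otimes R$-modules.
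\end{definition}

The next proposition is a telescopic version of a $K(n)$-local result of Li and Zhang \cite{LZ}.

\begin{proposition}\label{prop:complete}
The map $\Pic\to\hPic$ is surjective, so $\hPic$ is the Hausdorff quotient of $\Pic$. Every homomorphism from a torsion-free abelian group to $\hPic$ lifts to $\Pic$.
\end{proposition}

\begin{proof}
The monoidal functor $\SpTn\to\lim_i\LMod_{M_i}(\SpTn)$ is fully faithful by Lemma~\ref{lem:tower}(1). Let $(X_i)$ be an object of the limit such that each $X_i$ is isomorphic to $M_i\otimes P$ for some invertible $P$, which may depend on $i$. We claim that $(X_i)$ is in the essential image.

Fix $k$, and consider the tower of fibers of the action maps $M_k\otimes X_i\to X_k$ for $i\ge k$. Each finite segment of it is the tensor product of an invertible object with the corresponding segment for $(M_i)$. The latter tower is $\Sigma M_k\otimes J^{\otimes(i+3)}$, which is pro-zero. So the tower of fibers is pro-zero, and $M_k\otimes\lim_iX_i\simeq X_k$. This proves the claim. It applies to the inverse system $(X_i^{-1})$ as well, so $\lim_iX_i$ is invertible.

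Thus the Picard space of $\SpTn$ is the limit of its images in the Picard spaces of the $M_i$. The Milnor sequence becomes
\[
0\to{\lim_i}^1A_i\to\Pic\to\hPic\to0,\qquad A_i=(\pi_0\LTn M_i)^\times.
\]
The left-hand group is a quotient of the algebraically compact group $\prod A_i/\bigoplus A_i$, so it is cotorsion \cite{Fuchs}. That is, $\Ext^1$ from a torsion-free group into it vanishes.
\end{proof}

\begin{lemma}\label{lem:closed}
The kernel of $\Pic\to\Pic(\SpKn)$ is closed.
\end{lemma}

\begin{proof}
Let $P$ be in its closure. For each $i$, the set of homotopy classes of trivializations of the module $L_{K(n)}(M_i\otimes P)$ is non-empty. It is finite, because $\pi_0L_{K(n)}M_i$ is finite \cite[\S8]{HoSt}. A compatible choice of trivializations lifts to a map $L_{K(n)}\Sph\to L_{K(n)}P$. This map is an isomorphism after tensoring with $M_1$, hence an isomorphism.
\end{proof}

\subsection{The cyclotomic tower}

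Put $\mathbf p=p$ for $p$ odd and $\mathbf p=4$ for $p=2$. Then $(\ZZ/\mathbf pp^j)^\times=\Delta\times G_j$, with $\Delta=(\ZZ/\mathbf p)^\times$ and $G_j=\ZZ/p^j$. By \cite{CSY}, the cyclotomic extension $\one[\omega_{\mathbf pp^j}]$ is a faithful Galois extension with this group. Its $\Delta$-fixed points form a faithful $G_j$-Galois extension $R_j$, and
\begin{equation}\label{eq:split}
\one[\omega_{\mathbf pp^j}]\simeq R_j\otimes\one[\omega_{\mathbf p}].
\end{equation}
Let $R_\infty=\colim_jR_j$. By Galois descent and Tate vanishing \cite{Kuhn}, the functor
\[
\Theta\colon\SpTn^{BG_j}\to\SpTn,\qquad \Theta(X)=(R_j\otimes X)^{hG_j}\simeq(R_j\otimes X)_{hG_j},
\]
is symmetric monoidal and preserves colimits. It is compatible with inflation along $G_{j+1}\to G_j$, and $R_j\otimes\Theta(X)\simeq R_j\otimes X$ equivariantly.

\begin{definition}
Let $L_j$ be the character of $G_j$ sending $1$ to $\exp(2\pi\sqrt{-1}/p^j)$. Define
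\[
N_j=\Theta(S^{L_j}),\qquad P_j=\Sigma^{-2}N_j,\qquad U_j=P_j\otimes P_{j+1}^{-p^n}.
\]
Let $a_j\colon\one\to N_j$ be the map induced by the Euler class.
\end{definition}

Note that $P_0=\one$ and $a_0=0$, and that $R_j\otimes P_k$ is a trivial $R_j$-module for $k\le j$. Every faithful character $\lambda$ of $G_j$ has $\Theta(S^\lambda)\simeq N_j$, because a power map of degree prime to $p$ is a $p$-local equivalence $S^{L_j}\to S^\lambda$.

\begin{lemma}\label{lem:Kn-trivial}
Each $P_j$ is $K(n)$-locally trivial.
\end{lemma}

\begin{proof}
Let $\ZZ\subseteq\Zp$ act on $R_\infty$. Then $K(n)$-locally $R_\infty^{h\ZZ}$ is the unit \cite{DH,CSY}. The action of $\ZZ$ on $S^{L_j}$ is trivial, since it factors through the connected group $\TT$. So $R_\infty\otimes P_j\simeq R_\infty$ equivariantly for $\ZZ$. Take fixed points.
\end{proof}

\begin{proposition}\label{prop:relation}
For every $i$ there is a power $q_i$ of $p$ with the following properties.
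\begin{enumerate}
\item $\Sigma^{2dq_i}\one\in\Pic_i$, and $U_j^{q_i}\in\Pic_i$ for all $j$.
\item For all $j$ and all positive multiples $m$ of $q_i$, the maps $M_i\otimes a_j^m$ and $M_i\otimes a_{j+1}^{p^nm}$ are isomorphic as objects under $M_i$.
\end{enumerate}
In particular, $P_j$ has $p$-power order in $\Pic/\Pic_i$, and $M_i\otimes a_j^m=0$ for large $m$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:periodicity} to $M_i$. Forgetting the action gives the claim about $\Sigma^{2dq_i}\one$. Now restrict along $L_{j+1}\colon G_{j+1}\to\TT$, note that $L_{j+1}^p=L_j$, and apply $\Theta$. This gives (2), together with an isomorphism of modules $M_i\otimes N_{j+1}^{p^nq_i}\simeq M_i\otimes N_j^{q_i}$. The latter proves the rest of (1). The final assertions follow by induction from $P_0=\one$ and $a_0=0$.
\end{proof}

\begin{lemma}\label{lem:divisible}
Let $Y\in\SpTn$ satisfy $R_\infty\otimes Y=0$. Let $V$ be compact, $y\in\pi_t(V\otimes Y)$ and $m\ge1$. For large $j$, the class $y$ lies in the image of
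\[
a_j^m\colon\pi_t(V\otimes Y\otimes N_j^{-m})\to\pi_t(V\otimes Y).
\]
\end{lemma}

\begin{proof}
The circle $S(L_j)$ is the mapping torus of the translation of $G_j$ by $1$. So the cofiber of $a_j\colon N_j^{-1}\to\one$ is $\Theta(DS(L_j)_+)=R_j^{h\ZZ}$. The $p$-th power maps $S(L_{j+1})\to S(L_j)$ induce the natural maps between these cofibers, and they also factor $a_j$ through $a_{j+1}$. Since $\colim_j R_j^{h\ZZ}\otimes Y=0$, the case $m=1$ follows. For the general case, iterate with the compact objects $V\otimes N_j^{-k}$ in place of $V$.
\end{proof}

\section{Twisted polynomial rings}\label{sec:TC}

In this section we construct the test spectrum. Put $V=M_1$.

\begin{theorem}\label{thm:test}
There are a non-zero $Y\in\SpTn$ with $R_\infty\otimes Y=0$ and positive integers $c_0,c_1$ such that, for all $j\ge1$ and all $t$, the image of
\[
a_j^{c_0}\colon\pi_t(V\otimes Y)\to\pi_t(V\otimes Y\otimes N_j^{c_0})
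\]
is a finite group of length at most $c_1j$.
\end{theorem}

Within this section, spectra are implicitly $p$-completed.

\subsection{Results from algebraic $K$-theory}

Put $h=n-1\geq 1$. Let $B$ be the $\EE_3$-form of $\mathrm{BP}\langle h\rangle$ from \cite{HW}. Let $E$ be the associated height $h$ Lubin--Tate theory over $\overline{\FF}_p$, with Morava stabilizer group $\mathbb G$. We use the following results.

\begin{enumerate}
\item[(K1)] \emph{Redshift and boundedness} \cite{HW}. We have $\LTn K(B)\ne0$. For $V'$ finite of type $n+1$, the spectrum $V'\otimes\TR(B)$ is bounded.

\item[(K2)] \emph{Adams operations} \cite[Theorem 5.4]{BHLS}. As an $\EE_1\otimes\mathbb A_2$-ring, $B$ has a locally unipotent $\ZZ$-action, with generator $\Psi$. There is a $\ZZ$-equivariant isomorphism of $\EE_1$-rings
\[
L_{T(h)}B\simeq E^{h(\mu_{p^h-1}\rtimes\widehat\ZZ)}.
\]
Here $\widehat\ZZ$ maps isomorphically to the Galois group of $\FF_p$, and $\Psi$ acts on $E$ by an element of infinite order in the central subgroup $\Zp^\times\subseteq\mathbb G$.

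\item[(K3)] \emph{Asymptotic constancy} \cite[Theorem 4.30]{BHLS}. Put $\mathcal W_k=\THH(\Sph^{B(p^k\ZZ)})$. For $V'$ finite of type $n+1$ and all large $k$, there is an isomorphism of $\mathcal W_k$-modules in cyclotomic spectra
\[
V'\otimes\THH(B^{hp^k\ZZ})\simeq V'\otimes\THH(B)\otimes\mathcal W_k.
\]

\item[(K4)] \emph{Purity and the trace} \cite{LMMT}. For a connective $T(n)$-acyclic $\EE_1$-ring $C$, there are natural isomorphisms
\[
\LTn\TC(C)\simeq\LTn K(C)\simeq\LTn K(L_{T(h)}C).
\]

\item[(K5)] \emph{Cyclotomic redshift} \cite[Theorem B]{BCSY}, in its finite-level form. For a $T(h)$-local $\EE_1$-ring $C$, there is a natural $(\ZZ/p^r)^\times$-equivariant isomorphism under $\LTn K(C)$
\[
\LTn K(C[\omega_{p^r}^{(h)}])\simeq\LTn K(C)\otimes\one[\omega_{p^r}].
\]

\item[(K6)] \emph{Continuity} \cite[\S2]{CMM}. On connective cyclotomic spectra, $\TC/p$ preserves colimits, and $\TC$ is $(-1)$-connective.
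\end{enumerate}

Let $R_j'$ be the height $h$ analogue of $R_j$. Apply (K5) to $C$ at level $\mathbf pp^j$, and to $C\otimes R_j'$ at level $\mathbf p$. Using \eqref{eq:split} and taking $\Delta$-fixed points, we get a $G_j$-equivariant isomorphism under $\LTn K(C)$
\begin{equation}\label{eq:redshift}
\LTn K(C\otimes R'_j)\simeq\LTn K(C)\otimes R_j.
\end{equation}

\subsection{Construction of the test spectrum}

For an $\EE_1$-ring $C$ with an automorphism $\psi$, let $C[t;\psi]$ be the twisted polynomial ring, graded with $t$ in weight one. Its topological Hochschild homology is graded, and Frobenius multiplies weights by $p$. The part of weight $w\geq1$ is
\begin{equation}\label{eq:weights}
\THH(C[t;\psi])_w\simeq\TT_+\otimes_{C_w}\THH(C;\psi^w),
\end{equation}
where $\THH(C;\psi^w)$ has coefficients in $C$ twisted by $\psi^w$. This is the usual formula for a tensor algebra \cite{LM}. The weights $1,p,p^2,\dots$ form a cyclotomic direct summand. We write
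\[
Z(C,\psi)=\bigoplus_{m\ge0}\THH(C[t;\psi])_{p^m},\qquad W(C,\psi)=\TC(Z(C,\psi)).
\]
For instance $Z(\Sph,1)=\bigoplus_m\Sigma^\infty_+\TT/C_{p^m}$, and $Z(B,1)=\THH(B)\otimes Z(\Sph,1)$.

\begin{lemma}\label{lem:untwisted}
We have $\LTn W(B,1)\ne0$. For $V'$ finite of type $n+1$, the spectrum $V'\otimes W(B,1)$ is bounded above.
\end{lemma}

\begin{proof}
The first part adapts an argument of \cite[\S3]{BHLS}. The ring map $t\mapsto t^p$ induces a cyclotomic self-map $s$ of $Z(\Sph,1)$, given by the projections $\TT/C_{p^m}\to\TT/C_{p^{m+1}}$. The ring map $t\mapsto1$ induces a cyclotomic map
\[
\cofib(1-s)=\colim_m\Sigma^\infty_+\TT/C_{p^m}\longrightarrow\Sph.
\]
It is a $p$-adic equivalence, as the projections have degree $p$. So $\TC(B)$ is the cofiber of a self-map of $W(B,1)$. Now apply (K1) and (K4).

The second part is the computation for polynomial rings in the style of \cite{HM}, and uses genuine fixed points. Put $X=V'\otimes\THH(B)$. The groups $\pi_tX^{C_{p^r}}$ are finite. By (K1), there is a $b$ such that their tower under the restriction maps is pro-zero for every $t>b$.

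The $C_{p^r}$-space $\TT/C_{p^m}$ has one $0$-cell and one $1$-cell, both with stabilizer $C_{p^{\min(m,r)}}$. So $(X\otimes(\TT/C_{p^m})_+)^{C_{p^r}}$ is an extension of $X^{C_{p^{\min(m,r)}}}$ and its suspension. Restriction lowers both $m$ and $r$ by one, respects these cells, and induces the restriction maps of $X$.

Hence the tower of fixed points of $X\otimes Z(\Sph,1)$ is a direct sum indexed by $m-r\in\ZZ$. Each summand is an extension of a reindexed copy of the tower for $X$ and its suspension. At any given stage $r$, only the finitely many terms $X^{C_{p^{r'}}}$ with $r'\le r$ occur. So the sum is pro-zero on $\pi_t$ for $t>b+1$. Thus $\TR$ is bounded above, and so is $\TC$.
\end{proof}

\begin{lemma}\label{lem:constancy}
For $V'$ finite of type $n+1$ and all large $k$, we have $V'\otimes W(B,\Psi^{p^k})\simeq V'\otimes W(B,1)$.
\end{lemma}

\begin{proof}
Put $S=\Sph^{B(p^k\ZZ)}$ and $A=B^{hp^k\ZZ}$. The counit $S\to\Sph$ makes $\Sph$ an $S$-algebra with an action of $p^k\ZZ$. Call the generator $g$. By local unipotence, $B\simeq A\otimes_S\Sph$ equivariantly. Hence
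\[
B[t;\Psi^{p^k}]\simeq A\otimes_S\Sph[t;g],
\]
where $\Sph[t;g]$ is a graded $S$-algebra with underlying graded ring $\Sph[t]$. Since $\THH$ preserves relative tensor products,
\[
Z(B,\Psi^{p^k})\simeq\THH(A)\otimes_{\mathcal W_k}Z(\Sph,g).
\]
Tensor with $V'$ and apply (K3). The result is $V'\otimes\THH(B)\otimes Z(\Sph,1)$.
\end{proof}

Fix a $v_n$-self-map $v$ of $V$, of degree $\delta>0$. By Lemmas~\ref{lem:untwisted} and~\ref{lem:constancy}, there is a $b$ such that $\pi_t(V/v\otimes W)=0$ for $t>b$, where $W$ is either $W(B,1)$ or $W(B,\Psi^{p^k})$ with $k$ large. For these $W$,
\begin{equation}\label{eq:range}
\pi_t(V\otimes W)\simeq\pi_t(V\otimes\LTn W)\qquad\text{for }t\ge b.
\end{equation}
Choose $t\ge b$ with $\pi_t(V\otimes W(B,1))\ne0$. By (K6), for large $N$ the map $V\otimes W\to V/v^N\otimes W$ is an isomorphism on $\pi_t$ for all of these $W$. Applying Lemma~\ref{lem:constancy} to $V/v^N$, we find that $\pi_t(V\otimes W(B,\Psi^{p^k}))\ne0$ for large $k$. We fix such a $k$ and put
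\[
\psi=\Psi^{p^k},\qquad W=W(B,\psi),\qquad Y=\LTn W.
\]
By \eqref{eq:range}, $Y\ne0$.

\subsection{The cyclotomic tower of the test spectrum}

The tower $R'_j$ is classified $K(h)$-locally by a character $\chi\colon\mathbb G\to\Zp^\times/\mathrm{torsion}\simeq\Zp$. On the center, $\chi$ is induced by $x\mapsto x^{\pm h}$ \cite{CSY}. So $\gamma=\chi(\psi)$ is non-zero. Let $e$ be its $p$-adic valuation.

Let $\SW_j$ be the spherical Witt vectors of the field with $p^{p^j}$ elements. Put
\[
B_j=B\otimes\SW_j,\qquad \widetilde B_j=\prod_{G_j}B_j.
\]
Let $\psi$ act on $B_j$ through $B$. Let it act on $\widetilde B_j$ by this action combined with translation by $\gamma$. The group $G_j$ acts on $\widetilde B_j$ by translation. Write $W_j=W(\widetilde B_j,\psi)$.

\begin{lemma}\label{lem:galois}
There is a $G_j$-equivariant isomorphism under $\LTn\TC(B_j[t;\psi])$
\[
\LTn\TC(\widetilde B_j[t;\psi])\simeq\LTn\TC(B_j[t;\psi])\otimes R_j.
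\]
\end{lemma}

\begin{proof}
By (K2), $L_{T(h)}B_j\simeq E^{h(\mu_{p^h-1}\rtimes p^j\widehat\ZZ)}$. The reduction of $\chi$ modulo $p^j$ vanishes on this subgroup. So there is a map of commutative algebras $R'_j\to L_{T(h)}B_j$ intertwining the actions of $\gamma$ and $\psi$. It splits the Galois extension. That is, it gives a $\ZZ\times G_j$-equivariant isomorphism $L_{T(h)}(B_j\otimes R'_j)\simeq L_{T(h)}\widetilde B_j$, where $\ZZ$ acts trivially on $R_j'$. Adjoin $t$, and apply (K4) and \eqref{eq:redshift}.
\end{proof}

\begin{lemma}\label{lem:orbits}
\begin{enumerate}
\item $W(B_j,\psi)\simeq W^{\oplus p^j}$, and the natural map $W\to W(B_j,\psi)$ is split injective.
\item $\colim_jW_j=0$.
\item There is a cofiber sequence $(W_j)_{hG_j}\to W^{\oplus p^j}\to T_j^{\oplus p^j}$ in which $T_j$ is $T(n)$-acyclic. For each $t$, the length of $\pi_t(V\otimes T_j)$ is at most a constant times $j$.
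\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cyclotomic spectrum $\THH(\SW_j)$ is $\SW_j$ with trivial action, and its Frobenius is induced by the Witt vector Frobenius $\phi$. Applying $\phi^{-m}$ in weight $p^m$ identifies $Z(B_j,\psi)$ with the tensor product of $Z(B,\psi)$ and the spectrum $\SW_j\simeq\Sph^{\oplus p^j}$. The unit of $\SW_j$ is a summand.

(2) The ring $\prod_{G_j}\Sph$, twisted by a non-trivial translation, has zero $\THH$. Hence
\[
\THH(\widetilde B_j;\psi^{p^m})\simeq
\begin{cases}
\prod_{G_j}\THH(B_j;\psi^{p^m}),& m\ge j-e,\\
0,& m<j-e.
\end{cases}
\]
By \eqref{eq:weights}, each weight of $Z(\widetilde B_j,\psi)$ vanishes for large $j$. Apply (K6).

(3) The ring $\widetilde B_j[t;\psi]$ is free over $B_j[t;\psi]$ on finitely many generators of weight zero. Restriction of scalars is $G_j$-invariant, so it gives a graded cyclotomic map
\[
Z(\widetilde B_j,\psi)_{hG_j}\to Z(B_j,\psi).
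\]
In the formula above it is induced by the sum over $G_j$. So it identifies the source with the part of weights $p^m$ with $m\ge j-e$. By (1) and (K6) we get the cofiber sequence, where $T_j$ is $\TC$ of the quotient of $Z(B,\psi)$ in weights $p^m$ with $m<j-e$.

Filter this quotient by weight. There are at most $j$ layers, and each has zero Frobenius. So by \cite{NS} the layers of $T_j$ are
\[
\Sigma\big(\THH(B[t;\psi])_{p^m}\big)_{h\TT}\simeq\Sigma\,\THH(B;\psi^{p^m})_{hC_{p^m}}.
\]
They are built from $B$ by colimits, and so are $T(n)$-acyclic.

The ring $B$ is connective of finite type with $\pi_0B=\Zp$. The normalized cyclic bar complex therefore bounds the mod $p$ homology of $\THH(B;\psi^{p^m})$ in each degree, independently of $m$. The homology of $BC_{p^m}$ has dimension at most one in each degree. So the layers are connective, and their numbers of cells in each dimension are bounded independently of $m$. Since $V$ has finite homotopy groups, the estimate follows.
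\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Write $X_j=\LTn\TC(B_j[t;\psi])$. By Lemma~\ref{lem:orbits}(1), $Y$ is a retract of $X_j$.

Let $V'$ be compact and $y\in\pi_*(V'\otimes Y)$. By Lemma~\ref{lem:orbits}(2), $y$ dies in $V'\otimes\LTn W_j$ for some $j$. By Lemma~\ref{lem:galois} it dies in $V'\otimes X_j\otimes R_j$, and hence in $V'\otimes Y\otimes R_j$. So the unit $Y\to Y\otimes R_\infty$ is zero on $\pi_*(V'\otimes-)$ for every compact $V'$. Take $V'=V\otimes R_l$ and compose with the multiplication of $R_\infty$. We see that $V\otimes Y\otimes R_l\to V\otimes Y\otimes R_\infty$ is zero on homotopy groups for all $l$. Thus $R_\infty\otimes Y=0$.

By $v$-periodicity, it suffices to prove the estimate for $b\le t<b+\delta$. The spectra $W_j$ are $(-1)$-connective. So we can choose $c_0$, independently of $j$, such that in this range
\[
\pi_t\big(V\otimes(W_j\otimes S^{c_0L_j})_{hG_j}\big)=0.
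\]
Tensor the isomorphism of Lemma~\ref{lem:galois} with $S^0\to S^{c_0L_j}$ and take homotopy orbits. This identifies $X_j\otimes a_j^{c_0}$ with a map having
\[
\LTn(W_j)_{hG_j}\longrightarrow\LTn(W_j\otimes S^{c_0L_j})_{hG_j}
\]
as a direct summand. By Lemma~\ref{lem:orbits}(3), the source of this summand is $Y^{\oplus p^j}$. We thus have a split injection $Y^{\oplus p^j}\to X_j$ that carries the image of
\begin{equation}\label{eq:transfer}
\pi_t(V\otimes(W_j)_{hG_j})\longrightarrow\pi_t(V\otimes Y)^{\oplus p^j}
\end{equation}
into the kernel of $a_j^{c_0}$. The Euler class is a natural transformation and the injection is split. So the image of \eqref{eq:transfer} lies in the kernel of $a_j^{c_0}$ on $Y^{\oplus p^j}$ itself.

By \eqref{eq:range}, the cokernel of \eqref{eq:transfer} embeds in $\pi_t(V\otimes T_j)^{\oplus p^j}$. Dividing lengths by $p^j$, the image of $a_j^{c_0}$ on $\pi_t(V\otimes Y)$ has length at most that of $\pi_t(V\otimes T_j)$. Lemma~\ref{lem:orbits}(3) finishes the proof.
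\end{proof}

\section{The telescopic Picard group}\label{sec:pic}

We now bound the orders of $P_j$ and $U_j$ from below, and deduce the main theorems. We keep $V=M_1$ and put $q=q_1$.

\subsection{Growth of orders}

\begin{proposition}\label{prop:order}
There is a $j_0$ with $P_{j_0}^q\notin\Pic_1$. For $j\ge j_0$, the order of $P_j$ in $\Pic/\Pic_1$ is a power of $p$ greater than $p^{n(j-j_0)}$.
\end{proposition}

\begin{proof}
The second claim follows from the first, because $P_j^{qp^{n(j-j_0)}}\equiv P_{j_0}^q$ by Proposition~\ref{prop:relation}.

Suppose that $P_j^q\in\Pic_1$ for all $j$, and put $c=dq$. Then $N_j^c\in\Pic_1$, so we may define self-maps
\[
\varphi_j\colon V\xrightarrow{\ a_j^c\ }V\otimes N_j^c\simeq V
\]
in $\SpTn$. The iterate $\varphi_j^m$ is $V\otimes a_j^{cm}$ followed by an isomorphism. In particular $\varphi_j$ is nilpotent.

Take $Y$ as in Theorem~\ref{thm:test}, and $t$ with $\pi_t(V\otimes Y)\ne0$. The image of $\varphi_j^{c_0}$ on this group is stable under $\varphi_j$ and has length at most $c_1j$. Therefore
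\[
\varphi_j^{c_0+c_1j}=0\quad\text{on }\pi_t(V\otimes Y).
\]

On the other hand, $V\otimes N_j^{-c}\simeq V$. So Lemma~\ref{lem:divisible} gives a $j_1$ such that $\varphi_{j_1}$ is non-zero on $\pi_t(V\otimes Y)$. By Proposition~\ref{prop:relation}(2), $\varphi_{j_1+s}^{p^{ns}}$ is then non-zero on $\pi_t(V\otimes Y)$ for all $s\geq 0$. This gives $p^{ns}<c_0+c_1(j_1+s)$ for all $s$, which is absurd.
\end{proof}

\subsection{Norms}

\begin{lemma}\label{lem:norm}
Let $c\in\ZZ$, and suppose that $R_j\otimes P_{j+1}^c\in\Pic_i(R_j)$ for all $i$. Then
\[
P'=P_{j+1}^{cp^j}\otimes\bigotimes_{k=1}^{j}P_k^{-c(p-1)p^{k-1}}
\]
belongs to $\Pic_1$.
\end{lemma}

\begin{proof}
Put $G=G_{j+1}$, $H=p^jG$, $R=R_{j+1}$ and $X=(\Sigma^{-2}S^{L_{j+1}})^{c}$. Then $R_j\otimes P_{j+1}^c=(R\otimes X)^{hH}$. Let
\[
\Nm\colon\SpTn^{BH}\to\SpTn^{BG}
\]
be the tensor product indexed by $G/H$. It is symmetric monoidal, preserves filtered colimits, and acts on representation spheres by induction.

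The representation induced from $L_{j+1}|_H$ is a sum of $p^j$ faithful characters. The one induced from the trivial character is the regular representation of $G_j$. It has $(p-1)p^{k-1}$ characters of order $p^k$ for $1\le k\le j$, and one trivial character. Hence $\Theta(\Nm X)\simeq P'$.

We have $\colim_i\Theta(\Nm D_i)\simeq\one$, and $D_1$ is compact. So for some $i$ the map $\varepsilon_1$ factors as
\[
D_1\xrightarrow{\ \iota\ }\Theta(\Nm D_i)\xrightarrow{\ \Theta(\Nm\varepsilon_i)\ }\one.
\]
Choose a trivialization of $R_j\otimes P_{j+1}^c$ modulo $M_{i+1}$, and reduce it modulo $M_i$. The result is an $H$-equivariant map $\theta\colon D_i\to R\otimes X$. The underlying spectrum of $X$ is $S^0$. By Lemma~\ref{lem:tower}(2), $\theta$ induces $x\mapsto\varepsilon_i(x)\,r$ on $K(n)$-homology, for some $r\in K(n)_0R$. Since $\theta$ is a trivialization, $r$ is a unit.

As $R$ is a commutative algebra with $G$-action, there is an equivariant multiplication map $\Nm R\to R$. Composing $\Nm\theta$ with it gives a $G$-equivariant map $\Nm D_i\to R\otimes\Nm X$. On $K(n)$-homology this map is $\varepsilon_i^{\otimes p^j}$ times a product $r'$ of conjugates of $r$. Extend it $R$-linearly, take $G$-fixed points, and precompose with $\iota$. We obtain a map
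\[
\theta'\colon D_1\to P'.
\]
Its composite with $P'\to R\otimes P'\simeq R$ induces $x\mapsto\varepsilon_1(x)\,r'$ on $K(n)$-homology.

The map $K(n)_*P'\to K(n)_*R$ is injective and $r'$ is a unit. So $\theta'$, viewed as a class in $\pi_0(M_1\otimes P')$, has Hurewicz image $1\otimes x'$ for a generator $x'$ of $K(n)_*P'$. The corresponding module map $M_1\to M_1\otimes P'$ is an isomorphism by Lemma~\ref{lem:tower}(3).
\end{proof}

\begin{proposition}\label{prop:U}
Let $m$ be a power of $p$. For every sufficiently large $j$, there is an $i$ such that $R_j\otimes U_j^m\notin\Pic_i(R_j)$.
\end{proposition}

\begin{proof}
We may enlarge $m$ so that $q$ divides it. Put $c=-p^nm$, so that $R_j\otimes U_j^m\simeq R_j\otimes P_{j+1}^c$. If no such $i$ exists, then the object $P'$ of Lemma~\ref{lem:norm} lies in $\Pic_1$.

Modulo $\Pic_1$ we have $P_k^c\equiv P_{j+1}^{cp^{n(j+1-k)}}$. Therefore $P'\equiv P_{j+1}^{cp^ju}$, where
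\[
u=1-(p-1)\sum_{k=1}^jp^{(n-1)(j+1-k)}.
\]
Since $n\ge2$, the integer $u$ is prime to $p$. So the order of $P_{j+1}$ in $\Pic/\Pic_1$ is at most $p^{n+j}m$. By Proposition~\ref{prop:order}, this order exceeds $p^{n(j+1-j_0)}$. Again because $n\geq 2$, the two bounds are incompatible for large $j$.
\end{proof}

\subsection{Constructing Picard elements}

\begin{theorem}\label{thm:main}
There is a continuous homomorphism $\prod_\NN\Zp\to\Pic(\SpTn)$ with $K(n)$-locally trivial image, whose composite to $\hPic$ is injective. Together with the subgroup $\Zn$ of \cite{Keidar}, it gives an injection
\[
\Zn\times\prod_\NN\Zp\hookrightarrow\Pic(\SpTn).
\]
\end{theorem}

\begin{proof}
Choose a function $\kappa\colon\ZZ_{\geq 1}\to\NN$ that takes each value infinitely often. Put $i(0)=1$ and $j(0)=0$. For $s\ge1$, put $m(s)=q_{i(s-1)}$. Using Proposition~\ref{prop:U}, choose $j(s)>j(s-1)$ and $i(s)>i(s-1)$ such that
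\begin{equation}\label{eq:choice}
R_{j(s)}\otimes U_{j(s)}^{p^sm(s)}\notin\Pic_{i(s)}(R_{j(s)}).
\end{equation}

By Proposition~\ref{prop:relation}, each $U_j$ has $p$-power order in each $\Pic/\Pic_i$, and $U_{j(s)}^{m(s)}\in\Pic_{i(s-1)}$. So the formula
\[
\Phi(x)=\bigotimes_{s\ge1}U_{j(s)}^{\,m(s)x_{\kappa(s)}},\qquad x=(x_l)_{l\in\NN}\in\prod_\NN\Zp,
\]
is a finite product in each $\Pic/\Pic_i$. It defines a continuous homomorphism $\Phi\colon\prod_\NN\Zp\to\hPic$.

Suppose that $x_l\ne0$. Choose $s$ with $\kappa(s)=l$ and $s\ge v_p(x_l)$, and consider the image of $\Phi(x)$ in
\[
\Pic(R_{j(s)})/\Pic_{i(s)}(R_{j(s)}).
\]
A factor with index $s'<s$ is trivial over $R_{j(s)}$, because $j(s')+1\le j(s)$. A factor with index $s'>s$ lies in $\Pic_{i(s)}$. The factor with index $s$ is non-trivial by \eqref{eq:choice}. So $\Phi$ is injective.

By Proposition~\ref{prop:complete}, $\Phi$ lifts to $\Pic$. The lift is continuous, since $\Pic$ carries the topology pulled back from $\hPic$. Its image lies in the closure of the subgroup generated by the $P_j$. It is therefore $K(n)$-locally trivial, by Lemmas~\ref{lem:Kn-trivial} and~\ref{lem:closed}. Finally, $\Zn$ injects into $\Pic(\SpKn)$ \cite[\S5]{Keidar}, so the two subgroups intersect trivially.
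\end{proof}

\begin{theorem}\label{thm:divisible}
There is a continuous homomorphism $\QQ_p\to\Pic(\SpTn)$ with $K(n)$-locally trivial image, whose composite to $\Pic/\Pic_1$ is non-zero. Hence the kernel of $K(n)$-localization has a non-zero divisible subgroup, and there is a continuous surjection $\Pic(\SpTn)\to\QQ_p/\Zp$.
\end{theorem}

\begin{proof}
Let $\alpha\in\ZZ[1/p]$. By Proposition~\ref{prop:relation}, the class of $P_j^{\alpha p^{nj}}$ in $\Pic/\Pic_i$ is independent of $j$ as soon as $\alpha p^{nj}\in q_i\ZZ$. So
\[
\Xi(\alpha)=\lim_{j\to\infty}P_j^{\alpha p^{nj}}
\]
defines a homomorphism $\ZZ[1/p]\to\hPic$. For $\alpha\in q_i\ZZ$ we may take $j=0$, so $\Xi(\alpha)$ is trivial modulo $\Pic_i$. Thus $\Xi$ extends continuously to $\QQ_p$. Modulo $\Pic_1$ we have $\Xi(qp^{-nj_0})\equiv P_{j_0}^q$, which is non-trivial by Proposition~\ref{prop:order}.

As in the previous proof, $\Xi$ lifts to $\Pic$, and the image of the lift is $K(n)$-locally trivial. This image is a non-zero quotient of $\QQ_p$, hence divisible. The image of $\QQ_p$ in the discrete group $\Pic/\Pic_1$ is the quotient by a proper open subgroup, so it is isomorphic to $\QQ_p/\Zp$. Being divisible, it is a direct summand. The projection onto it gives the required surjection.
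\end{proof}

\end{document}
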